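\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\def\R{\mathbb R}
\def\Cyl{\mathcal C}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Interior continuity and Lipschitz regularity for anisotropic equations with fast growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $u_t-\dv DF(\nabla u)=f$ and the functional $\int F(\nabla u)-fu$, where $f$ is bounded, $F=G^p$, $p>1$, and $G$ is a positive coercive convex function with roughly symmetric sublevel sets. We first prove that bounded solutions and bounded minimizers are continuous, however fast $F$ grows. We then prove that they are locally Lipschitz in space under a condition which allows every polynomial growth, as well as sums of powers and iterated exponentials acting in different directions. No gap condition, doubling condition or bound on the ellipticity ratio is required.
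\end{abstract}

\section{Introduction}

We study the interior regularity of the bounded solutions of
\begin{equation}\label{eq}
u_t-\dv DF(\nabla u)=f,
\end{equation}
where $F:\R^n\to[1,\infty)$ is convex and $f$ is bounded. This equation is the gradient flow of
\begin{equation}\label{fun}
\int F(\nabla u)-fu,
\end{equation}
and we treat the local minimizers of \eqref{fun} as well. Two integrands to keep in mind are
\begin{equation}\label{ex}
e^{\alpha_1|\xi|}+e^{\alpha_2\xi_1}\quad(0<\alpha_1\le\alpha_2),\qquad\qquad
|\xi|^{3/2}+\max(|\xi_1|,|\xi_2|)^{10}+e^{e^{|\xi_1+\xi_n|}} .
\end{equation}
They are not radial, they do not split along the coordinates, and they violate the doubling condition $F(2\xi)\le CF(\xi)$. The classical gradient estimates lose the ratio of the extreme eigenvalues of $D^2F$ and recover it by the Sobolev inequality. They therefore need the growth rates in different directions to be close to each other. The problem we address is whether such \emph{gap conditions} can be removed for bounded solutions.

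\medskip

For integrands growing between two powers $p$ and $q$, Marcellini \cite{M1} obtained Lipschitz bounds when $q/p$ is below a threshold which tends to $1$ with the dimension. Bella and Sch\"affner \cite{BS} improved the threshold. For large gaps minimizers may be unbounded \cite{G,M1}. For bounded minimizers the general results still need a gap of the type $q<p+2$, see \cite{Ch,CKP}. De Filippis \cite{DF2} has recently constructed scalar non-Lipschitz minimizers of autonomous strictly convex integrals, so convexity alone is not enough.

More is known under special structures. Bousquet and Brasco \cite{BB} proved that bounded minimizers for $\sum|\xi_i|^{p_i}$, $p_i\ge2$, are Lipschitz with no gap condition. Lee, Ok and Stroffolini \cite{LOS} treat orthotropic functionals with Orlicz growth, and Strong \cite{St} treats powers of the distance to a set.

For the equation \eqref{eq}, gradient bounds under restrictions on the ellipticity ratio are due to Lieberman \cite{L2}, B\"ogelein, Duzaar and Marcellini \cite{BDM} and De Filippis \cite{DF1}. The orthotropic equation with one exponent is studied in \cite{BBLV}. Oh \cite{O} removes the gap for radial double phase systems with a coefficient depending on time only.

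Exponential growth was considered by Lieberman \cite{L1} and Marcellini \cite{M2}; see also \cite{MP,BM}. The most recent result we know of is that of Eleuteri, Perrotta and Treu \cite{EPT}, who cover fast and slow growth together. For the first integrand in \eqref{ex} it reads as follows \cite[Example 2.3]{EPT}:

\smallskip
{\em If $f=0$ and $\alpha_2/\alpha_1<1+2/n$, the local minimizers are locally Lipschitz.}

\medskip

We replace the bounds on the eigenvalues of $D^2F$ by two assumptions, with constants $p>1$ and $\Lambda\ge1$:
\begin{itemize}
\item[(H1)] $F^{1/p}$ is convex, and $F(\xi)\to\infty$ as $|\xi|\to\infty$;
\item[(H2)] $F(-\xi/\Lambda)\le\Lambda F(\xi)$ for all $\xi$.
\end{itemize}
The integrand need not be differentiable or strictly convex. The convexity in (H1) is stable under sums and maxima, and (H2) holds when $F$ is even. Weak solutions and local minimizers are defined in Section 2.

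\begin{theo}\label{th1}
Assume {\rm(H1)} and {\rm(H2)}, and let $f\in L^\infty$. Then every bounded weak solution of \eqref{eq}, and every bounded local minimizer of \eqref{fun}, is continuous. On a compact subset of the domain, the modulus of continuity depends only on $n$, $F$, $\|u\|_\infty$, $\|f\|_\infty$ and the distance to the boundary.
\end{theo}

No upper bound on $F$ appears in this statement. For the gradient estimate we ask that the sets $K(k)=\{F\le k\}$ keep dilating, possibly very slowly, when the level is raised to a fixed power:
\begin{itemize}
\item[(H3)] there are $N\ge2$, levels $k_1\ge3$, $k_{i+1}=k_i^N$, and numbers $\beta_i$ such that
$$(1+\beta_i)K(k_i)\subset K(k_{i+1}),\qquad \frac1{\Lambda i^2}\le\beta_i\le\frac1i,\qquad\sum_{i\ge1}\beta_i=\infty .$$
\end{itemize}

\begin{theo}\label{th2}
Assume in addition {\rm(H3)}. Then the functions in Theorem \ref{th1} are locally Lipschitz in $x$ and locally $\frac12$-H\"older in $t$, with bounds depending on the same quantities.
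\end{theo}

Condition (H3) holds with $\beta_i=1/i$ whenever $F(2\xi)\le(1+F(\xi))^{C}$. Under (H1) this covers every $F$ of polynomial growth. It also covers the first integrand in \eqref{ex}, whose minimizers are locally bounded by Morrey's theorem. They are thus locally Lipschitz \emph{for all $\alpha_1$ and $\alpha_2$}.

Next let $F=1+\sum_s\varphi_s(\|\xi\|_s)$ be a finite sum, where the $\|\cdot\|_s$ are seminorms whose sum is a norm, and each $\varphi_s(t)$ is either $t^{q_s}$ with $q_s>1$, or $\exp\circ\dots\circ\exp(t^{q_s})$ with $q_s\ge1$. For large $F$, the radial derivative $\xi\cdot DF$ is bounded by a finite product $CF\log F\,\log\log F\cdots$. Integration along rays gives (H3) with $\beta_i=c/(i\log i\,\log\log i\cdots)$ for large $i$. So Theorem \ref{th2} applies to all these integrands.

One cannot take $p=1$: for $F=1+|\xi|$, every nondecreasing absolutely continuous function of $x_1$ is a minimizer with $f=0$. Nor can one allow infinite values in Theorem \ref{th1}. If $F=1+|\xi|^2$ for $|\xi_n|\le1$ and $F=+\infty$ elsewhere, then $x_n+g(x_1,\dots,x_{n-1})$ has no other competitor of finite energy, for any $g\in H^1\cap L^\infty$. We do not know whether (H2) or (H3) can be dropped. Note also that (H1) excludes nearly linear growth and is not implied by the usual $(p,q)$ bounds on $D^2F$, so our theorems do not contain all the results quoted above.

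\medskip

The main step is a two-point estimate, Lemma \ref{two}, which bounds the difference between the sup- and inf-convolutions of $u$ by the conjugate $F^*$. It starts from the doubling of variables of Ishii and Lions \cite{IL}. The resulting matrix inequality is conjugated by the square root of the diffusion matrix, as Demengel \cite{D} does for the pseudo $p$-Laplacian. We then integrate this inequality, instead of using it at a maximum point, and we estimate the measure of the contact sets in the manner of Cabr\'e \cite{Ca} and Savin \cite{Sa}. To pass from continuity to the gradient bound we use an energy inequality in which $D^2F$ does not appear, Lemma \ref{energy}. It rests on a Bochner identity, of the kind used in \cite{OS,CM}, and is combined with a Bernstein type weight and De Giorgi's iteration.

In Section 2 we reduce both theorems to estimates for smooth solutions. These estimates are proved in Section 3.

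\section{Weak solutions and smooth solutions}

\subsection{Definitions and the a priori estimates}

{\em Notations: $B_r$ is the open ball of radius $r$ centered at $0$, $Q_r=B_r\times(-r^2,0]$ and $Q_r(x,t)=(x,t)+Q_r$. On functions of $(x,t)$, the symbols $\nabla$, $D^2$ and $\dv$ act on $x$ only. A cut-off function for $Q_{r-\rho}\subset Q_r$ is a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $Q_{r-\rho}$, vanishing near the parabolic boundary of $Q_r$, with $|\nabla\zeta|^2+|D^2\zeta|+|\zeta_t|\le C\rho^{-2}$. We write $F^*(e)=\sup_\xi(e\cdot\xi-F(\xi))$.}

\medskip
Condition (H1) remains true when $p$ decreases, so we assume $p\le2$. It implies $F\ge c|\xi|^p$. Hence $F^*$ is finite, $F^*\ge-F(0)$ and $F^*(0)\le0$. By convexity (H2) remains true when $\Lambda$ is increased beyond $F(0)$. We may therefore assume
\begin{equation}\label{growth}
\Lambda^{-1}|\xi|^p\le F(\xi)\le\bar F(|\xi|)
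\end{equation}
for some continuous increasing function $\bar F$.

\begin{defi}
A bounded function $u$ on an open subset of $\R^{n+1}$, with $\nabla u\in L^1_{loc}$, is a weak solution of \eqref{eq} if there is $\sigma\in L^1_{loc}$ such that $\sigma\in\partial F(\nabla u)$ a.e., $\sigma\cdot\nabla u\in L^1_{loc}$, and $u_t=\dv\sigma+f$ in the sense of distributions.

A function $u\in W^{1,1}_{loc}(\Omega)$, with $F(\nabla u)\in L^1_{loc}$, is a local minimizer if it minimizes \eqref{fun} in $u+W^{1,1}_0(B)$ for every ball $B\Subset\Omega$.
\end{defi}

For a weak solution $\sigma\cdot\nabla u=F(\nabla u)+F^*(\sigma)$, so both terms on the right are locally integrable.

We call $F$ \emph{regular} if it is smooth and $\varepsilon I\le D^2F\le\varepsilon^{-1}I$ for some $\varepsilon>0$. No estimate will depend on this $\varepsilon$.

\begin{theo}\label{apriori}
Let $F\ge1$ be regular and satisfy {\rm(H1)}, {\rm(H2)} and \eqref{growth}. Let $u$ and $f$ be smooth on $\overline{Q_1}$ and satisfy \eqref{eq}, with $|u|,|f|\le M$ and $M\ge1$.

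\noindent 1) In $Q_{1/2}$, $u$ has a modulus of continuity depending only on $n,p,\Lambda,\bar F,M$.

\noindent 2) If {\rm(H3)} holds, then $|u(x,t)-u(y,s)|\le C(|x-y|+|t-s|^{1/2})$ in $Q_{2/5}$, where $C$ depends in addition on $(k_i)$ and $(\beta_i)$.
\end{theo}

\subsection{Weak solutions are limits of smooth solutions}

\begin{lemme}\label{approx}
Let $F^{(j)}(\xi)=\min_\eta\big(F(\eta)+\frac j2|\xi-\eta|^2\big)$. There are regular integrands $F_j\ge1$ with
\begin{equation}\label{Fj}
F^{(j)}\le F_j\le F+\frac{1+|\xi|^2}j,\qquad F_j^*(e)\le F^*(e)+\frac{|e|^2}{2j},
\end{equation}
which satisfy {\rm(H1)}, {\rm(H2)}, \eqref{growth}, and also {\rm(H3)} if $F$ does, with parameters independent of $j$.
\end{lemme}

\begin{proof}
Let $\psi_j$ be an even mollifier supported in $B_{1/j}$, and $F_j=F^{(j)}*\psi_j+|\xi|^2/j$. Since $0\le D^2F^{(j)}\le jI$, the function $F_j$ is regular and $F^{(j)}\le F^{(j)}*\psi_j\le F^{(j)}+1/j$. This gives \eqref{Fj}. It also gives \eqref{growth}, because $F^{(j)}\ge F^{(1)}\ge c|\xi|^p$.

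By Minkowski's inequality, the nonnegative functions with convex $p$-th root form a class stable under sums and averages. It is also stable under minimization in some of the variables, and it contains $|\cdot|^2$ since $p\le2$. This gives (H1).

Let $\eta$ realize the minimum defining $F^{(j)}(\xi)$. Using $-\eta/\Lambda$ as a competitor, we get $F_j(-\xi/\Lambda)\le\Lambda F_j(\xi)+1$. This gives (H2) with a larger constant. If $F_j(\xi)\le k_i$, then $F(\eta)\le k_i$, and the competitor $(1+\beta_i)\eta$ gives
$$F_j((1+\beta_i)\xi)\le k_{i+1}+4k_i+1\le k_{i+2}.$$
One of the series $\sum\beta_{2i}$, $\sum\beta_{2i+1}$ diverges. Along the corresponding subsequence $F_j$ satisfies (H3), with $N^2$ in place of $N$ and a larger $\Lambda$.
\end{proof}

We now derive Theorems \ref{th1} and \ref{th2} from Theorem \ref{apriori}. Translations and the scaling $u\mapsto r^{-1}u(rx,r^2t)$ do not change $F$. It is therefore enough to approximate $u$ in $L^2(Q_1)$ by uniformly bounded smooth solutions for the $F_j$, with uniformly bounded right hand sides. Let $|u|,|f|\le M$, and let the subscript $\epsilon$ denote mollification in all the variables.

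\medskip
\noindent{\bf Weak solutions.} We may assume that $u$ is defined near the closure of $\mathcal O=B_2\times(-2,1)$. Following Brezis and Ekeland \cite{BE}, consider
$$\Gamma_\epsilon=F(\nabla u_\epsilon)+F^*(\sigma_\epsilon)-\sigma_\epsilon\cdot\nabla u_\epsilon\ge0 .$$
By (H2), $-e\cdot\xi\le\Lambda F^*(e)+\Lambda^2F(\xi)$. Jensen's inequality then gives $\Gamma_\epsilon\le C\,(F(\nabla u)+|F^*(\sigma)|)_\epsilon$, and this bound converges in $L^1(\mathcal O)$. Since $\Gamma_\epsilon\to0$ a.e., we get $\Gamma_\epsilon\to0$ in $L^1(\mathcal O)$.

Let $U$ solve $U_t-\dv DF_j(\nabla U)=f_\epsilon$ in $\mathcal O$, with $U=u_\epsilon$ on the parabolic boundary. This problem is uniformly parabolic, so $U$ exists and is smooth inside $\mathcal O$ \cite{LSU}. By comparison $|U|\le4M$. We subtract $\partial_tu_\epsilon=\dv\sigma_\epsilon+f_\epsilon$, test with $U-u_\epsilon$, and apply Fenchel's inequality to the two cross terms:
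\begin{align*}
\frac12\frac d{dt}\int_{B_2}(U-u_\epsilon)^2&=-\int_{B_2}(DF_j(\nabla U)-\sigma_\epsilon)\cdot(\nabla U-\nabla u_\epsilon)\\
&\le\int_{B_2}F_j(\nabla u_\epsilon)+F_j^*(\sigma_\epsilon)-\sigma_\epsilon\cdot\nabla u_\epsilon\\
&\le\int_{B_2}\Gamma_\epsilon+j^{-1}\big(1+|\nabla u_\epsilon|^2+|\sigma_\epsilon|^2\big).
\end{align*}
If $j=j(\epsilon)$ tends to infinity fast enough, then $U\to u$ in $L^2(\mathcal O)$.

\medskip
\noindent{\bf Local minimizers.} We may assume $B_2\Subset\Omega$. Let $U$ minimize
$$\int_{B_2}F_j(\nabla U)-f_\epsilon U+\tfrac12(U-u_\epsilon)^2\quad\text{in }u_\epsilon+H^1_0(B_2).$$
Then $|U|\le2M$, and $U$ is a smooth stationary solution with right hand side $f_\epsilon+u_\epsilon-U$. Compare $U$ with $u_\epsilon$ and let $j(\epsilon)\to\infty$ fast enough. By \eqref{Fj} and Jensen's inequality, the upper limit of the minima is at most $\int_{B_2}F(\nabla u)-fu$. A subsequence of the $U$ thus converges, weakly in $W^{1,p}$ and strongly in $L^2$, to some $\bar u\in u+W^{1,p}_0(B_2)$. We have $F_j\ge F^{(i)}$ for $j\ge i$, and $F^{(i)}\uparrow F$. Lower semicontinuity gives
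$$\int_{B_2}F(\nabla\bar u)-f\bar u+\tfrac12(\bar u-u)^2\le\int_{B_2}F(\nabla u)-fu,$$
and the minimality of $u$ forces $\bar u=u$.

\section{Proof of Theorem \ref{apriori}}

The quantities listed in Theorem \ref{apriori} are called the data. Unless otherwise stated, the constants $c,C$ and the meaning of ``large'' depend only on the data. We use the notation
$$\sigma=DF(\nabla u),\quad d=\dv\sigma,\quad E=F(\nabla u),\quad W=\sigma\cdot\nabla u+F(0),\quad X=\sigma\cdot\nabla .$$
By convexity,
\begin{equation}\label{W}
1\le E\le W,\qquad F^*(\sigma)\le W,\qquad|\sigma|\le F^*(\sigma)+\bar F(1)\le CW.
\end{equation}

\subsection{Tools for the proofs}

Put $\theta=1-1/p$. The convexity of $F^{1/p}$ gives
\begin{equation}\label{H1}
D^2F\ge\theta\,\frac{DF\otimes DF}F,\qquad F^*(DF(\xi))\ge(p-1)F(\xi)-pF(0)^{1/p}F(\xi)^\theta .
\end{equation}
The second inequality says that the tangent plane to $F^{1/p}$ at $\xi$ lies below $F^{1/p}$ at $0$.

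By \eqref{growth}, for large $k$ the set $K(k)$ contains a ball $B_{\varrho(k)}$, where $\varrho(k)\uparrow\infty$ is determined by $\bar F$. If $k\ge2F(0)$, then (H2) and convexity give $-K(k)\subset2\Lambda^2K(k)$. John's theorem, applied to $K(k)\cap-K(k)$, provides a symmetric positive matrix $P=P(k)$ with
\begin{equation}\label{john}
P\overline{B_1}\subset K(k)\subset P\overline{B_\nu},\qquad\nu=2\Lambda^2\sqrt n,\qquad|P^{-1}|\le\nu/\varrho(k).
\end{equation}

The first lemma transfers information from space to time. The barriers are built from the functions introduced by Cellina \cite{Ce}.

\begin{lemme}\label{time}
Let $k$ be large, $h>0$ and $\frac12\le r\le1$. Let $z$ be a Lipschitz function with $|u-z|\le h$ and $F(\nabla z)\le k$ in $Q_r$. Then, in $Q_{r-1/10}$,
$$|u(x,t)-u(x,s)|\le3h+(nk/h+M)|t-s| .$$
\end{lemme}

\begin{proof}
Fix $(x,s)$ and put $\lambda=h/k$. The function
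$$V(y,t)=u(x,s)+3h+\lambda F^*\Big(\frac{y-x}\lambda\Big)+\Big(\frac n\lambda+M\Big)(t-s)$$
satisfies $DF(\nabla V)=(y-x)/\lambda$, so it is a supersolution. Fenchel's inequality gives $z(y,s)-z(x,s)\le\lambda F^*((y-x)/\lambda)+h$. Hence $u\le V$ at time $s$. Since $\lambda F^*(e/\lambda)\ge\varrho(k)|e|-h$, we also have $u\le V$ for $|y-x|=1/10$ and $t\ge s$, provided $\varrho(k)\ge20M$. By comparison $u(x,t)\le V(x,t)$ for $t\ge s$, and $F^*(0)\le0$. The lower bound follows by considering $-u(-x,t)$, which solves an equation with the same $F$.
\end{proof}

\begin{lemme}\label{energy}
Let $\Phi\ge0$ be nondecreasing and locally Lipschitz on $[0,\infty)$, and let $\Psi(s)=\int_0^s\Phi$. Let $\phi\ge0$ be smooth and vanish near the parabolic boundary of a cylinder contained in $Q_1$. Then, with $\Phi,\Phi',\Psi$ evaluated at $E$ and integrals taken over this cylinder,
\begin{multline*}
c\iint\phi\Big(\Phi'\frac{(XE)^2}E+\Phi d^2\Big)\le\iint\Psi\phi_t+\Phi\,D^2\phi(\sigma,\sigma)\\
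+C\iint_{\{\phi>0\}}(E\Phi'+\Phi)\Big(\frac{(X\phi)^2}\phi+f^2\phi\Big).
\end{multline*}
Here $c$ and $C$ depend only on $n$ and $p$.
\end{lemme}

\begin{proof}
Let $A=D^2F(\nabla u)$ and $H=\tr((D\sigma)^2)=\tr((A^{1/2}D^2uA^{1/2})^2)$, so that $H\ge d^2/n$. We have
$$X\sigma=A\nabla E,\qquad\dv(X\sigma)=H+Xd,\qquad E_t=Xd+Xf .$$
Therefore $E_t-\dv(X\sigma)+H=Xf$. We multiply by $\Phi\phi$ and integrate by parts. In the term containing $\nabla\phi$ we write
$$X\sigma\cdot\nabla\phi=X(X\phi)-D^2\phi(\sigma,\sigma)$$
and integrate by parts once more. With $\mathcal D=\dv(\Phi\sigma)=\Phi'XE+\Phi d$, and dropping the nonnegative term at the final time, we obtain
$$\iint\phi\,(\Phi'A\nabla E\cdot\nabla E+\Phi H)\le\iint\Psi\phi_t+\Phi D^2\phi(\sigma,\sigma)+\mathcal D\,(X\phi-f\phi)-\Phi fX\phi .$$
By \eqref{H1}, $A\nabla E\cdot\nabla E\ge\theta(XE)^2/E$. Moreover $\mathcal D^2\le(E\Phi'+\Phi)(\Phi'(XE)^2/E+\Phi d^2)$. Young's inequality ends the proof.
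\end{proof}

\subsection{The two-point estimate}

The next lemma will be applied after a change of variables. In this subsection we assume only what is stated in the lemma, and the constants depend only on $n,p,\nu$. We write $\Cyl_r=B_r\times(-r,0]$ and $a=2+4/\theta$.

\begin{lemme}\label{two}
There is $\delta_0=\delta_0(n,p,\nu)\in(0,\frac14)$ with the following property. Let $0<\delta\le\delta_0$ and $R=\delta^{-2a-8}$. Let $F>0$ be regular, with $F^{1/p}$ convex and
$$\overline{B_1}\subset\{F\le1\}\subset\overline{B_\nu},\qquad F(0)\le\delta^a .$$
Let $u$ be a smooth solution of \eqref{eq} on $\overline{\Cyl_{2R}}$ with $|f|\le1/R$. Suppose that a Lipschitz function $z$ satisfies there
$$|u-z|\le1,\qquad F((1+\delta)\nabla z)\le\delta^a .$$
Then $w(x,t)=\max_{|e|\le R}\big(u(x+e,t)-F^*(e)\big)$ satisfies
$$F(\nabla w)\le\delta^{-2}\ \text{ a.e. in }\Cyl_R,\qquad0\le(w-u)(0,0)\le\delta .$$
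\end{lemme}

\begin{proof}
On $\Cyl_R$ we also define
$$v(x,t)=\min_{|e|\le R}\big(u(x-e,t)+F^*(e)\big),\quad S=w-v,\quad\sigma^+=DF(\nabla w),\quad\sigma^-=DF(\nabla v).$$
The functions $w$ and $-v$ are Lipschitz and semiconvex, and $v\le u\le w$. Replacing $u$ and $z$ by $-u(-x,t)$ and $-z(-x,t)$ preserves the assumptions and exchanges the roles of $w$ and $v$. So we give the arguments for $w$ only. We shall prove that $S(0,0)\le\delta$.

\medskip\noindent{\em Step 1: pointwise bounds.} By Fenchel's inequality,
\begin{equation}\label{fz}
(1+\delta)\,e\cdot\nabla z\le F^*(e)+\delta^a\quad\text{for all }e.
\end{equation}
Hence $u(x+e,t)-u(x,t)-F^*(e)\le2+(\delta^a-\delta F^*(e))/(1+\delta)$. Since $F^*\ge-\delta^a$, this gives $w-u\le3$. It also shows that a maximizer $e$ satisfies $F^*(e)\le5/\delta$, and so $|e|\le F^*(e)+1\le6/\delta<R$.

Let $w$ be differentiable at $(x,t)$, and put $y=x+e$. Then $\nabla w(x,t)=\nabla u(y,t)=DF^*(e)$. Thus, with $A=D^2F(\nabla w(x,t))=D^2F^*(e)^{-1}$,
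\begin{equation}\label{contact}
e=\sigma^+(x,t)=\sigma(y,t),\qquad w_t(x,t)=(d+f)(y,t),\qquad D^2u(y,t)\le A^{-1}.
\end{equation}
In particular $w_t\le n+1$. By \eqref{H1}, $F(\nabla w)\le C/\delta\le\delta^{-2}$. By convexity $F(c\delta\nabla w)\le1$, so $|\nabla w|\le C/\delta$. Altogether,
\begin{equation}\label{bounds}
\begin{gathered}
0\le S\le6,\qquad S_t\le2n+2,\\
F(\nabla w)+F(\nabla v)+|\nabla w|+|\nabla v|+|\sigma^\pm|\le C/\delta .
\end{gathered}
\end{equation}

\medskip\noindent{\em Step 2: differential inequalities.} Suppose also that $w(\cdot,t)$ is twice differentiable at $x$. The function $(x',y')\mapsto u(y',t)-w(x',t)-F^*(y'-x')$ has a local maximum at $(x,y)$. Hence, for all vectors $\xi,\eta$,
$$D^2w(x,t)\xi\cdot\xi\ge D^2u(y,t)\eta\cdot\eta-A^{-1}(\eta-\xi)\cdot(\eta-\xi).$$
Take for $\xi$ the columns of $A^{1/2}$, take $\eta=s\xi$, and sum. We get
$$\tr(AD^2w)\ge s^2d(y,t)-n(s-1)^2 .$$
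Choose $s=1\pm R^{-1/2}$ according to the sign of $d(y,t)$, so that $s^2d\ge d+R^{-1/2}|d|$. With \eqref{contact} we obtain
\begin{equation}\label{sub}
\dv\sigma^+\ge w_t+R^{-1/2}|w_t|-\frac CR,\qquad\dv\sigma^-\le v_t-R^{-1/2}|v_t|+\frac CR .
\end{equation}
These inequalities hold in the sense of distributions for a.e.\ $t$. Indeed, let $w_\epsilon$ be a mollification of $w(\cdot,t)$. By semiconvexity, $\dv DF(\nabla w_\epsilon)$ is bounded below and converges a.e.\ to $\tr(AD^2w)$, so Fatou's lemma applies.

Next let $\mathcal B=(\sigma^+-\sigma^-)\cdot\nabla S\ge0$. We claim that
\begin{equation}\label{alg}
|\sigma^\pm\cdot\nabla S|\le\mathcal B+C(\mathcal B/\delta)^{1/2}.
\end{equation}
Consider $g(s)=F(\nabla v+s\nabla S)$ on $[0,1]$. By \eqref{H1} and \eqref{bounds}, $\mathcal B=\int_0^1g''\ge c\delta\min(g')^2$. The function $g'$ is monotone and its end values $\sigma^\mp\cdot\nabla S$ differ by $\mathcal B$. This proves \eqref{alg}.

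\medskip\noindent{\em Step 3: the displacements are small on most of a level set.} Let $\ell\in[\delta/4,\delta/2]$, $r\in[R/2,R]$ and $\rho=\delta R$. Define
$$U=\{S>\ell\}\cap\Cyl_r,\qquad U^*=U\cap\Cyl_{r-\rho},\qquad U'=\{S>\ell+\delta^2\}\cap\Cyl_{r-2\rho}.$$
Let $\eta$ and $\eta'$ be Lipschitz cut-off functions for $\Cyl_{r-\rho}\subset\Cyl_r$ and $\Cyl_{r-2\rho}\subset\Cyl_{r-\rho}$, with first derivatives bounded by $C/\rho$. Subtract the inequalities \eqref{sub} and test with $(S-\ell)_+\eta$. Using \eqref{bounds}, we get
$$\iint_{U^*}\mathcal B+R^{-1/2}(S-\ell)(|w_t|+|v_t|)\le C\delta^{-2}R^{-1}|U| .$$
Let $\chi=\min(1,\delta^{-2}(S-\ell)_+)$. By \eqref{alg} and the Cauchy--Schwarz inequality,
\begin{equation}\label{small}
\iint_{U^*}|\sigma^\pm\cdot\nabla\chi|+\chi(|w_t|+|v_t|)\le C\delta^{-4}R^{-1/2}|U|=C\delta^a|U| .
\end{equation}
Now test the first inequality in \eqref{sub} with $(w-z+1)\chi\eta'$. Since $0\le w-z+1\le5$, the bounds \eqref{bounds} and \eqref{small} give
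$$\iint\chi\eta'\,\sigma^+\cdot\nabla(w-z)\le C\delta^a|U| .$$
On the other hand $\sigma^+\cdot\nabla w\ge F^*(\sigma^+)$, so by \eqref{fz}
$$\sigma^+\cdot\nabla(w-z)\ge\frac\delta{1+\delta}\big(F^*(\sigma^+)+\delta^a\big)-\delta^a .$$
The nonnegative function $F^*(\sigma^+)+\delta^a$ therefore has integral at most $C\delta^{a-1}|U|$ on $U'$. The same holds for $\sigma^-$. Let $\mathcal G$ be the set of points of $U'$ where $w$ and $v$ are differentiable and
$$F^*(\sigma^\pm)\le\delta^{a-2},\qquad|w_t|+|v_t|\le\delta .$$
By Chebyshev's inequality and \eqref{small},
\begin{equation}\label{bad}
|U'\setminus\mathcal G|\le C\delta|U| .
\end{equation}
Define $s$ by $s^p=\delta^{a-2}$, so that $s^{p-1}=\delta^4$. By convexity $F^{1/p}\le s+\delta^{a/p}\le2s$ on $\overline{B_s}$. Hence $s|e|\le F^*(e)+(2s)^p$ for all $e$, and $|\sigma^\pm|\le C\delta^4$ on $\mathcal G$.

\medskip\noindent{\em Step 4: the two contact sets are disjoint.} Let $(x,t)\in\mathcal G$ and $y=x+\sigma^+(x,t)$. By \eqref{bounds}, the functions $w$ and $S$ change by at most $C\delta^3$ between $(x,t)$ and $(y,t)$. Moreover $w(x,t)-u(y,t)=-F^*(\sigma^+)\le\delta^a$. So, for small $\delta$,
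$$(y,t)\in U^+:=U\cap\{w-u<\delta/8\}.$$
By \eqref{contact}, the smooth map $(y,t)\mapsto(y-\sigma(y,t),t)$ sends this point to $(x,t)$. Its Jacobian there is $\det(I-AD^2u)$. The matrix $I-AD^2u$ has nonnegative eigenvalues, and $|d(y,t)|\le2\delta$. Thus
$$0\le\det(I-AD^2u)\le(1-d/n)^n\le e^{2\delta}.$$
The area formula gives $|\mathcal G|\le e^{2\delta}|U^+|$. In the same way $|\mathcal G|\le e^{2\delta}|U^-|$, where $U^-=U\cap\{u-v<\delta/8\}$. Since $S>\delta/4$ on $U$, the sets $U^+$ and $U^-$ are disjoint. With \eqref{bad} we conclude that
\begin{equation}\label{decay}
|U'|\le\big(\tfrac12e^{2\delta}+C\delta\big)|U|\le\tfrac34|U| .
\end{equation}

\medskip\noindent{\em Step 5: iteration.} Starting from $\ell=\delta/4$ and $r=R$, we can apply \eqref{decay} $\lfloor1/(4\delta)\rfloor$ times. We obtain
$$|\{S>\delta/2\}\cap\Cyl_{R/2}|\le Ce^{-c/\delta}R^{n+1}.$$
If $S(0,0)>\delta$, then \eqref{bounds} shows that the set on the left contains $\Cyl_{c\delta^2}$. Since $R$ is a fixed power of $1/\delta$, this is impossible for small $\delta$.
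\end{proof}

\subsection{Proof of the continuity estimate}

We return to the setting of Theorem \ref{apriori}. With $\nu$ as in \eqref{john}, define for $j\ge0$
$$\delta_j=\delta_0e^{-j^5},\qquad R_j=\delta_j^{-2a-8},\qquad h_0=M,\qquad h_{j+1}=\delta_jh_j .$$
Since $h_j\le M\exp(-\sum_{i<j}i^5)$, the series $\sum R_jh_j$ converges.

\begin{prop}\label{zj}
Let $l_0$ be large, and suppose that for all $j\ge0$
\begin{equation}\label{lj}
l_{j+1}\ge\delta_j^{-a-2}\max\{F((1+\delta_j)\xi):\ \xi\in K(l_j)\}.
\end{equation}
Then there are Lipschitz functions $z_j$ with $|u-z_j|\le h_j$ and $F(\nabla z_j)\le l_j$ in $Q_{9/10}$.
\end{prop}

\begin{proof}
Put $s_j=2R_jh_j\max(\nu/\varrho(l_0),l_0^{-1/2})$. For large $l_0$ we have $l_0\ge2F(0)$, $\sum s_j<1/10$, and $MR_jh_j\le l_0$ for all $j$. Take $z_0=0$ on $Q_1$, and suppose that $z_j$ has been constructed on $Q_r$.

Let $h=h_j$, $k=\delta_j^2l_{j+1}$ and $P=P(k)$. The maximum in \eqref{lj} is at least $l_j$, so $\delta_j^ak\ge l_j\ge l_0$. For $(x_0,t_0)\in Q_{r-s_j}$ set
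$$\tilde u(y,s)=h^{-1}u\big(x_0+hP^{-1}y,\ t_0+h^2s/k\big),\qquad\tilde F(\xi)=F(P\xi)/k,$$
and define $\tilde z$ from $z_j$ in the same way. By \eqref{john} and the choice of $s_j$, these functions are defined on $\overline{\Cyl_{2R_j}}$. The function $\tilde u$ solves the equation associated with $\tilde F$, with a right hand side bounded by $Mh/k\le1/R_j$. By \eqref{john} and \eqref{lj}, all the assumptions of Lemma \ref{two} hold with $\delta=\delta_j$.

In the original variables the function $w$ of that lemma becomes
$$z_{j+1}(x,t)=\max_{|Pe|\le R_jh}\Big(u(x+e,t)-\frac hkF^*\Big(\frac{ke}h\Big)\Big),$$
which does not depend on $(x_0,t_0)$. Hence $|u-z_{j+1}|\le\delta_jh_j$ and $F(\nabla z_{j+1})\le\delta_j^{-2}k=l_{j+1}$ throughout $Q_{r-s_j}$.
\end{proof}

By \eqref{growth}, the choice $l_{j+1}=\delta_j^{-a-2}\bar F(2(\Lambda l_j)^{1/p})$ satisfies \eqref{lj}, and it depends only on the data. Proposition \ref{zj} and Lemma \ref{time} then give, in $Q_{4/5}$ and for every $j$,
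$$|u(x,t)-u(y,s)|\le5h_j+(\Lambda l_j)^{1/p}|x-y|+(nl_j/h_j+M)|t-s| .$$
Since $h_j\to0$, this proves part 1) of Theorem \ref{apriori}.

\subsection{Proof of the integrability of all the powers of $F(\nabla u)$}

From now on we assume (H3). It allows a more economical choice of the levels.

\begin{lemme}\label{levels}
There are increasing integers $i_j\le C(j+1)$, depending only on the data, such that $l_j=k_{i_j}$ satisfies the assumptions of Proposition \ref{zj}.
\end{lemme}

\begin{proof}
Take $i_0$ so large that $k_{i_0}$ is admissible as $l_0$ and $k_{i_0+j}\ge\delta_j^{-a-2}$ for all $j$. Given $i_j$, let $n_j\ge i_j$ be the first integer with $\sum_{i=i_j}^{n_j}\beta_i\ge\delta_j$, and put $i_{j+1}=n_j+2$. Then
$$(1+\delta_j)K(k_{i_j})\subset K(k_{n_j+1}),\qquad k_{i_{j+1}}\ge k_{n_j+1}^2\ge\delta_j^{-a-2}k_{n_j+1},$$
so \eqref{lj} holds. By the minimality of $n_j$,
$$\sum_{i_j\le i<i_{j+1}}\beta_i\le\delta_j+2/i_j .$$
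Since $\sum\beta_i=\infty$, we must have $i_j\le j^2$ for infinitely many $j$. If such a $j$ is large, then $\beta_{i_j}\ge1/(\Lambda j^4)\ge\delta_j$, and so $i_{j+1}=i_j+2\le(j+1)^2$. By induction, all later increments are equal to $2$.
\end{proof}

\begin{prop}\label{moments}
For every $m\ge1$ one has $\iint_{Q_{3/5}}E^m\le C_m$, where $C_m$ depends only on $m$ and the data.
\end{prop}

\begin{proof}
Here the constants may depend on $m$, but not on $j$. Put $I(r)=\iint_{Q_r}E^mW^2$. For large $j$ write
$$h=h_j,\qquad k=k_{i_j},\qquad k'=k_{i_j+1},\qquad\beta=\beta_{i_j},\qquad P=P(k).$$

\noindent{\em Step 1: a smooth comparison function.} By \eqref{john}, $|z_j(x,t)-z_j(y,t)|\le\nu|P(x-y)|$. Together with Lemma \ref{time}, this shows that $z_j$ has oscillation at most $Ch$ on each cylinder
$$\{|P(x-x_0)|\le h\}\times[t_0-h^2/k,t_0],\qquad(x_0,t_0)\in Q_{7/10}.$$
Average $z_j$ over these cylinders, with a fixed smooth kernel rescaled to them. By Jensen's inequality and the oscillation bound, we obtain a smooth $Z$ on $Q_{7/10}$ with
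$$F(\nabla Z)\le k,\qquad|u-Z|\le C_0h,\qquad|Z_t|\le\frac{Ck}h,\qquad|D^2Z(\sigma,\sigma)|\le\frac Ch|P\sigma|^2 .$$
By \eqref{john} and \eqref{W}, $|P\sigma|\le F^*(\sigma)+k\le W+k$.

Let $Y=X(u-Z)$. By (H3), $(1+\beta)XZ\le F^*(\sigma)+k'\le W+k'$. Since $Xu=W-F(0)$, we get $Y\ge\frac\beta2W-2k'$, and therefore
\begin{equation}\label{Y}
\beta^2W^2\le8Y^2+32k'^2 .
\end{equation}

\noindent{\em Step 2: a concave weight.} Let $\mu\ge2$, to be chosen, and set
$$\omega=\frac{u-Z}h,\qquad g(\omega)=1-\frac1\mu e^{\mu(\omega-C_0)},\qquad\gamma=-g''(\omega).$$
Then $\frac12\le g\le1$, $\ (g')^2\le|g'|=\gamma/\mu$, and $\mu e^{-2C_0\mu}\le\gamma\le\mu$. Let $\zeta$ be a cut-off function for $Q_{r-\rho}\subset Q_r$, with $r\le7/10$, and let $\phi=\zeta^2g(\omega)$. Since $D^2u(\sigma,\sigma)=XE$,
\begin{align*}
\phi_t&=g\,(\zeta^2)_t+\zeta^2g'\,\frac{d+f-Z_t}h,\qquad\qquad X\phi=2g\zeta X\zeta+\zeta^2g'\,\frac Yh,\\
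D^2\phi(\sigma,\sigma)&=-\zeta^2\gamma\,\frac{Y^2}{h^2}+\zeta^2g'\,\frac{XE-D^2Z(\sigma,\sigma)}h+4g'\zeta\,\frac{Y\,X\zeta}h+g\,D^2(\zeta^2)(\sigma,\sigma).
\end{align*}
We apply Lemma \ref{energy} with $\Phi(s)=s^m$. By Young's inequality, the two terms containing $d$ and $XE$ are absorbed by the left hand side, at the cost of $C\zeta^2(g')^2E^{m+2}/h^2$. The other terms are estimated by \eqref{W} and Step 1. We obtain, with constants independent of $\mu$,
$$\frac1{h^2}\iint\zeta^2\gamma E^m\Big[Y^2-\frac{C_1}\mu\big(Y^2+W^2+k^2\big)\Big]\le\frac C{\rho^2}I(r).$$
We may assume $C_1\ge1$, and we choose $\mu=32C_1/\beta^2$. By \eqref{Y} the bracket is at least $\beta^2W^2/32-3k'^2$. Distinguishing whether $W\ge16k'/\beta$ or not, and using $E\le W$, we see that
$$E^m\Big(\frac{\beta^2}{32}W^2-3k'^2\Big)\ge\frac{\beta^2}{64}E^mW^2-C\Big(\frac{k'}\beta\Big)^{m+2}.$$
The bounds on $\gamma$ now give
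\begin{equation}\label{hole}
I(r-\rho)\le Ce^{2C_0\mu}\Big(\frac{h^2}{\rho^2}I(r)+\mu\Big(\frac{k'}\beta\Big)^{m+2}\Big).
\end{equation}

\noindent{\em Step 3: iteration.} By Lemma \ref{levels} and (H3), $\mu\le Cj^4$ and $\log k'\le2^{Cj}$. On the other hand $h_j\le Me^{-(j-1)^5}$. So for large $j$, \eqref{hole} with $\rho=\sqrt{h_j}$ gives
$$I(r-\sqrt{h_j})\le\tfrac12I(r)+\tfrac12L_j,\qquad L_j=\exp(2^{C_2j}).$$
We apply this $2^{j^2}$ times, noting that $2^{j^2}\sqrt{h_j}\le2^{-j}$ for large $j$. With $r_j=\frac7{10}-2^{1-j}$ we find $I(r_j)\le2^{-2^{j^2}}I(r_{j+1})+L_j$. Hence there is $j_0$, depending only on $m$ and the data, such that $r_{j_0}\ge3/5$ and
$$\frac{I(r_j)}{L_j}\le\frac12\,\frac{I(r_{j+1})}{L_{j+1}}+1\qquad\text{for }j\ge j_0 .$$
Since $u$ is smooth, $I(7/10)$ is finite. It follows that $I(r_{j_0})\le2L_{j_0}$, and $W\ge1$ gives the result.
\end{proof}

\subsection{Proof of the Lipschitz estimate}

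Suppose that $E$ takes a value $k\ge20$ at a point $(x,t)\in Q_{1/2}$. If $E>2k$ somewhere in $Q_{1/k}(x,t)$, we move to such a point, update $k$, and repeat. The radii add up to at most $1/10$, and the process stops because $E$ is bounded. We reach a point $(x_0,t_0)$, with a value $k$ at least as large as the initial one, such that
$$E(x_0,t_0)=k,\qquad E\le2k\ \text{ in }Q_{1/k}(x_0,t_0)\subset Q_{3/5}.$$
We show that $k$ cannot be large. Until this is done, cylinders are centered at $(x_0,t_0)$.

Choose $i$ with $k_{i-1}<2k\le k_i$. In $Q_{1/k}$ we have $\beta_i\,\sigma\cdot\nabla u\le F((1+\beta_i)\nabla u)\le k_{i+1}\le(2k)^{N^2}$. By \eqref{W} and \eqref{growth}, there is $b\ge1$, depending only on the data, such that for large $k$
$$|\sigma|+|\nabla u|+M\le k^b\quad\text{in }Q_{1/k}.$$
It follows that
\begin{equation}\label{osc}
\mathop{\rm osc}_{Q_\epsilon(x,t)}u\le Ck^b\epsilon\qquad\text{whenever }Q_\epsilon(x,t)\subset Q_{1/k}.
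\end{equation}
Indeed, by the equation, a smooth spatial average of $u$ over the ball of radius $\epsilon$ has time derivative at most $Ck^b/\epsilon$ in absolute value.

For $i\ge0$ define
$$\ell_i=\Big(\frac34-2^{-i-2}\Big)k,\quad\tau_i=2^{-i-4},\quad r_i=\frac{1+2^{-i}}{2k},\quad\rho_i=\frac{2^{-i-3}}k,\quad U_i=\{E>\ell_i\}\cap Q_{r_i}.$$
Thus $\ell_{i+1}=\ell_i+2\tau_ik$ and $r_{i+1}=r_i-2\rho_i$. Let $\chi=(E-\ell_i-\tau_ik)_+$. We use Lemma \ref{energy} with $\Phi(s)=(s-\ell_i)_+$, and with $\phi$ the square of a cut-off function for $Q_{r_i-\rho_i}\subset Q_{r_i}$. Since $E\le2k$, it gives
\begin{equation}\label{cacc}
\iint_{Q_{r_i-\rho_i}}(X\chi)^2+\chi^2d^2\le Ck^{2+2b}\rho_i^{-2}|U_i| .
\end{equation}

By continuity $|U_i|>0$. Define $\epsilon$ by $|Q_\epsilon|=2|U_i|/\tau_i$, and suppose first that $\epsilon\le\rho_i$. For $(x,t)\in Q_{r_i-\rho_i}$, let $z(x,t)$ be the mean value of $u$ on $Q_\epsilon(x,t)$. By \eqref{osc} and Jensen's inequality,
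$$|u-z|\le Ck^b\epsilon,\qquad F(\nabla z)\le\ell_i+2k\,\frac{|U_i|}{|Q_\epsilon|}=\ell_i+\tau_ik .$$
By convexity $X(u-z)\ge E-F(\nabla z)$, so $\chi X(u-z)\ge\chi^2$. Let $\zeta$ be a cut-off function for $Q_{r_{i+1}}\subset Q_{r_i-\rho_i}$. Integrating by parts and using \eqref{cacc}, we get
\begin{align*}
(\tau_ik)^2|U_{i+1}|&\le\iint\zeta\chi X(u-z)=-\iint(u-z)\big(\zeta X\chi+\zeta\chi d+\chi X\zeta\big)\\
&\le Ck^{1+2b}\,\frac\epsilon{\rho_i}\,|U_i| .
\end{align*}
If $\epsilon>\rho_i$, the resulting bound on $|U_{i+1}|$ is trivial, because $U_{i+1}\subset U_i$. In both cases
$$|U_{i+1}|\le Ck^{2b}\,16^i\,|U_i|^{1+\frac1{n+2}} .$$
By induction $|U_i|\le16^{-(n+2)i}|U_0|$, provided $|U_0|\le ck^{-2b(n+2)}$. Proposition \ref{moments} gives $|U_0|\le C_m(k/2)^{-m}$. With $m=2b(n+2)+1$, the proviso holds for large $k$. Then $E\le3k/4$ in $Q_{1/(2k)}$, which contradicts $E(x_0,t_0)=k$.

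\medskip
\noindent{\bf Conclusion.} There is a constant $k$, depending only on the data, such that $F(\nabla u)\le k$ in the cylinder $Q_{1/2}$ centered at the origin. By \eqref{growth}, this bounds $\nabla u$ there. Lemma \ref{time}, with $z=u$ and $h=|t-s|^{1/2}$, gives the estimate in time in $Q_{2/5}$. This proves part 2) of Theorem \ref{apriori}, and Theorems \ref{th1} and \ref{th2} follow by Subsection 2.2. \qed

\begin{thebibliography}{99}

\bibitem{BM} L. Beck, G. Mingione, {\em Lipschitz bounds and nonuniform ellipticity}, Comm. Pure Appl. Math. 73 (2020), 944--1034.

\bibitem{BS} P. Bella, M. Sch\"affner, {\em On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE 13 (2020), 2241--2257.

\bibitem{BDM} V. B\"ogelein, F. Duzaar, P. Marcellini, {\em Parabolic equations with $p,q$-growth}, J. Math. Pures Appl. 100 (2013), 535--563.

\bibitem{BB} P. Bousquet, L. Brasco, {\em Lipschitz regularity for orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. 36 (2020), 1989--2032.

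\bibitem{BBLV} P. Bousquet, L. Brasco, C. Leone, A. Verde, {\em Gradient estimates for an orthotropic nonlinear diffusion equation}, arXiv:2105.04108.

\bibitem{BE} H. Brezis, I. Ekeland, {\em Un principe variationnel associ\'e \`a certaines \'equations paraboliques. Le cas ind\'ependant du temps}, C. R. Acad. Sci. Paris S\'er. A 282 (1976), 971--974.

\bibitem{Ca} X. Cabr\'e, {\em Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997), 623--665.

\bibitem{CKP} M. Carozza, J. Kristensen, A. Passarelli di Napoli, {\em Higher differentiability of minimizers of convex variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 395--411.

\bibitem{Ce} A. Cellina, {\em Uniqueness and comparison results for functionals depending on $\nabla u$ and on $u$}, SIAM J. Optim. 18 (2007), 711--716.

\bibitem{Ch} H. J. Choe, {\em Interior behaviour of minimizers for certain functionals with nonstandard growth}, Nonlinear Anal. 19 (1992), 933--945.

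\bibitem{CM} A. Cianchi, V. Maz'ya, {\em Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018), 569--599.

\bibitem{DF1} C. De Filippis, {\em Gradient bounds for solutions to irregular parabolic equations with $(p,q)$-growth}, arXiv:2004.01452.

\bibitem{DF2} C. De Filippis, {\em Necessity of Ladyzhenskaya \& Ural'tseva's sufficient conditions in nonuniform ellipticity}, arXiv:2608.30898.

\bibitem{D} F. Demengel, {\em Lipschitz interior regularity for the viscosity and weak solutions of the pseudo $p$-Laplacian equation}, Adv. Differential Equations 21 (2016), 373--400.

\bibitem{EPT} M. Eleuteri, S. Perrotta, G. Treu, {\em Local Lipschitz continuity for energy integrals under unified general growth of fast and slow type}, arXiv:2607.29425.

\bibitem{G} M. Giaquinta, {\em Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.

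\bibitem{IL} H. Ishii, P.-L. Lions, {\em Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, Linear and quasilinear equations of parabolic type, Amer. Math. Soc., Providence, 1968.

\bibitem{LOS} M. Lee, J. Ok, B. Stroffolini, {\em Lipschitz regularity for orthotropic functionals with general growth}, arXiv:2607.04773.

\bibitem{L1} G. M. Lieberman, {\em On the regularity of the minimizer of a functional with exponential growth}, Comment. Math. Univ. Carolin. 33 (1992), 45--49.

\bibitem{L2} G. M. Lieberman, {\em Gradient estimates for a new class of degenerate elliptic and parabolic equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 21 (1994), 497--522.

\bibitem{M1} P. Marcellini, {\em Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991), 1--30.

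\bibitem{M2} P. Marcellini, {\em Regularity for some scalar variational problems under general growth conditions}, J. Optim. Theory Appl. 90 (1996), 161--181.

\bibitem{MP} P. Marcellini, G. Papi, {\em Nonlinear elliptic systems with general growth}, J. Differential Equations 221 (2006), 412--443.

\bibitem{O} J. Oh, {\em Gradient regularity without gap conditions for parabolic double phase systems with coefficients depending only on time}, arXiv:2611.13529.

\bibitem{OS} S. Ohta, K.-T. Sturm, {\em Bochner--Weitzenb\"ock formula and Li--Yau estimates on Finsler manifolds}, Adv. Math. 252 (2014), 429--448.

\bibitem{Sa} O. Savin, {\em Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{St} A. Strong, {\em Regularity of minimisers for the $p$-distance functional}, arXiv:2611.14450.

\end{thebibliography}
\end{document}
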